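\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sd}{\mathbin{\triangle}}
\numberwithin{equation}{section}

\begin{document}

\title{\large WHITTAKER REALIZATIONS, HECKE EIGENFUNCTIONS AND THE SUPREMUM CONJECTURE OVER $\Fq(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
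\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove the supremum conjecture for newforms of squarefree level on $\PGL_2$ over $\Fq(T)$, for large fixed $q$. A normalized newform whose level has norm $N$ is $O(N^{\varepsilon})$ as soon as $q>2^{1/\varepsilon}$. The best exponent previously known exceeded $1/4$ for every $q$. We also determine the value distribution of each newform as $q\to\infty$. For a level of degree $n$ it is that of the trace of a random matrix in $\mathrm{USp}(2^{n-3})$, and it tends to Berry's Gaussian law as $n\to\infty$. The main tool is a vanishing theorem: every stalk of the Hecke eigensheaf lives in two consecutive degrees.
\end{abstract}

\tableofcontents

\section{Introduction}

The stationary states of a quantum system solve an eigenvalue problem, and for a chaotic system they can almost never be written down. One therefore looks for qualitative information. The two most basic questions are how large such a state can be, and how its values are distributed.

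\subsection{Quantum chaos}

Berry \cite{Be} predicted that the eigenfunctions of a chaotic system behave like random waves. Their values should be Gaussian, and their suprema should grow very slowly. The standard testing ground is an arithmetic surface, where the Hecke operators single out a basis of eigenfunctions. There the Gaussian law was conjectured by Hejhal and Rackner \cite{HR}, and the bound $O(\lambda^\varepsilon)$ on compact sets by Iwaniec and Sarnak \cite{IS}, who proved $O(\lambda^{5/24+\varepsilon})$. Here $\lambda$ is the Laplace eigenvalue.

\subsection{The Hannay--Berry model}

Kurlberg and Rudnick \cite{KR} studied these questions in a simplified setting, the quantized cat map with Planck constant $1/p$. They conjectured that its Hecke eigenfunctions are bounded by $2$ and are distributed like the trace of a random matrix in $\mathrm{SU}(2)$. Gurevich and Hadani \cite{GH} obtained the bound by attaching a perverse sheaf to each eigenfunction; see also Kurlberg \cite{Ku}. Their work is our starting point. We ask whether perverse sheaves give equally strong answers for the automorphic forms that the model imitates.

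\subsection{The conjectures for automorphic forms}

We work in the level aspect. Let $f$ be a newform of squarefree level $N$, trivial central character and bounded eigenvalue, normalized to have mean square $1$. The \emph{supremum conjecture} asserts that
\begin{equation}\label{conj}
\|f\|_\infty\ll_\varepsilon N^{\varepsilon}.
\end{equation}
Some restriction on the level and the character is necessary \cite{Te}. The baseline exponent is $1/2$. It was first lowered by Blomer and Holowinsky \cite{BH}, later to $1/3$ by Harcos and Templier \cite{HT}, and to $1/4$ by Khayutin, Nelson and Steiner \cite{KNS}.

The closest predecessor of this paper is the work of Sawin \cite{Sa} on the same problem over $\Fq(T)$. He reduced it to the stalks of the Hecke eigensheaf of Drinfeld and Laumon \cite{Dr,La}, and bounded these stalks by means of the characteristic cycle. His exponent is $1/4+\alpha_q$, where $\alpha_q>0$ tends to $0$ as $q\to\infty$.

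\subsection{Supremum and value distribution over $\Fq(T)$}

We remove the $1/4$. For every $q$ and $\varepsilon>0$ we prove
$$
\|f\|_\infty\ll_{q,\varepsilon}N^{\frac{\log 2}{\log q}+\varepsilon},
$$
so that (\ref{conj}) holds over $\Fq(T)$ for each $\varepsilon$ once $q$ is large enough. We also prove the Gaussian law for every individual newform, in the limit where first $q$ and then the degree of the level tend to infinity. The precise statements are Theorems \ref{sup} and \ref{dist}.

\section{The Function Field Model}

\subsection{Configuration space}

Let $X=\PP^1$ over $\Fq$, with function field $F=\Fq(T)$ and adeles $\mathbb A$. The characteristic is arbitrary. Fix a reduced effective divisor $D$ of degree $n$, and put $N=q^n$. For a place $v$ write $q_v=q^{\deg v}$. Our configuration space is
$$
Y_D=\PGL_2(F)\backslash \PGL_2(\mathbb A)/K_0(D),
$$
where $K_0(D)$ is the group of invertible integral matrices that are upper triangular modulo $D$. Let $\mu$ be its invariant probability measure.

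A point of $Y_D$ is a rank two vector bundle $\cE$ on $X$ with a marked line in each fibre over $D$, taken up to tensoring with line bundles. Its mass is proportional to $1/|\mathrm{Aut}\,\cE|$. Here automorphisms preserve the marked lines and are counted modulo scalars.

\subsection{Hecke eigenfunctions}

A \emph{newform of level $D$} is a function $f$ on $Y_D$ that generates an irreducible cuspidal representation of conductor $D$. Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbb C$. We use the Langlands correspondence in the following form.

\begin{theorem}[Drinfeld; see \cite{Lf}]\label{langlands}
To $f$ there corresponds a lisse sheaf of rank two on $X\setminus D$, pure of weight $0$, with trivial determinant and with non-trivial unipotent monodromy at every point of $D$. Its direct image $\cL$ on $X$ has the same local $L$-factors as $f$.
\end{theorem}

A pure lisse sheaf is geometrically semisimple, so the unipotent monodromy forces $\cL$ to be geometrically irreducible. Thus, for every non-empty open $U\subset X_{\overline{\mathbb F}_q}$,
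\begin{equation}\label{H1}
H^r_c(U,\cL)=0\quad\text{for } r\neq 1 .
\end{equation}
The Euler--Poincar\'e formula gives $\dim H^1(X_{\overline{\mathbb F}_q},\cL)=n-4$. In particular $n\ge4$.

The Hecke eigenvalues of $f$ form the real multiplicative function $a$ on effective divisors given by $\sum_{e\ge0}a(ev)u^e=\det(1-u\Fr_v\,|\,\cL_v)^{-1}$.

\section{Universal Supremum Bound}

\begin{theorem}[Universal supremum bound]\label{sup}
There is an absolute constant $C$ such that every newform of squarefree level $D$ satisfies
$$
\|f\|_\infty\le C\sqrt q\;2^{n}(\log n)^2\,\|f\|_2 .
$$
In particular, if $q>2^{1/\varepsilon}$, then $\|f\|_\infty\ll_{q,\varepsilon}N^\varepsilon\|f\|_2$.
\end{theorem}

A newform can be scaled to be real valued, as formula (\ref{whit}) will show.

\begin{theorem}[Value distribution]\label{dist}
Fix $n\ge4$. Take any sequence of real newforms $f$ with $\|f\|_2=1$, of squarefree levels of degree $n$, along which $q\to\infty$. Then the distribution of $f$ on $(Y_D,\mu)$ converges weakly to that of the trace of a Haar-random matrix in $\mathrm{USp}(2^{n-3})$. As $n\to\infty$, this law converges to the standard Gaussian.
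\end{theorem}

\noindent\textbf{Comments.}
\begin{enumerate}
\item \textbf{Relation to the Kurlberg--Rudnick conjecture.} In the normalization (\ref{whit}), we will see that $|f|\le2^{n-3}$ outside a set of measure $O_n(1/q)$. For $n=4$ one finds the bound $2$ and the group $\mathrm{SU}(2)$ of the cat map. The Gaussian appears because the rank of the eigensheaf grows with the level.

\item \textbf{The new step.} A value of $f$ is a sum of Hecke eigenvalues over a hyperplane in a projective space. The hyperplane may be tangent to the singularities of the relevant sheaf along large linear subspaces. These correspond to the virtual cusps of \cite{Sa}. We show that along them the obstruction to Poincar\'e duality is again built from symmetric powers of $\cL$. By (\ref{H1}), the obstruction then has square-root cancellation of its own. The characteristic cycle cannot see this, since it does not know that $\cL$ is irreducible.

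\item \textbf{What is not proved.} For fixed $q$ our exponent is $\log2/\log q$ and not $0$. The Gaussian law is obtained only when $q$ is large in terms of $n$. We do not treat other curves or number fields.
\end{enumerate}

\section{Whittaker Realizations}

\subsection{Realizations}

Let $V_d$ be the space of binary forms of degree $d$. We identify effective divisors with non-zero forms up to scalars, and from now on write them multiplicatively.

A \emph{realization of degree $d$} of a point $\cE\in Y_D$ is a line subbundle $\cN\subset\cE$ whose fibres over $D$ are the marked lines, with $\deg(\cE/\cN)-\deg\cN=d+2$. It has an extension class
$$
z\in H^1(X,\cO(-d-2))=V_d^*,
$$
and we denote the point by $[d,z]$. Every point has realizations of arbitrarily large degree. Indeed, weak approximation supplies infinitely many $\cN$, while only finitely many line subbundles have degree above a given bound.

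Realizations correspond to upper triangular representatives in $\PGL_2(\mathbb A)$. Fix a non-trivial character $\psi$ of $\Fq$. After scaling $f$, the Whittaker expansion (see \cite{We,Sa}) reads
\begin{equation}\label{whit}
f([d,z])=q^{-(d+1)/2}\sum_{0\ne m\in V_d}a(m)\,\psi(z(m)).
\end{equation}
We keep this normalization. Let $\mu_d$ be the law of $[d,z]$ for uniformly random $z$.

\begin{lemma}\label{norm}
We have $\|f\|_2^2\gg(\log n)^{-4}$ with an absolute constant, and $\|f\|_2^2=1+O_n(q^{-1/2})$.
\end{lemma}

\begin{proof}
This is the usual Rankin--Selberg computation. Long horocycles equidistribute, so $\frac12(\mu_d+\mu_{d+1})\to\mu$ as $d\to\infty$. By Parseval, the $\mu_d$-mean of $f^2$ is $(q-1)q^{-d-1}\sum_{\deg E=d}a(E)^2$. Comparing Euler factors gives
$$
\sum_E a(E)^2u^{\deg E}=\frac{(1+u)(1-qu^2)}{1-qu}\,P(u)\prod_{v\mid D}(1+u^{\deg v})^{-1}.
$$
Here $P$ is the adjoint $L$-function, a polynomial of degree $2n-6$ whose inverse roots have modulus $\sqrt q$ \cite{De2}. Therefore
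$$
\|f\|_2^2=(1-q^{-1})(1-q^{-2})\,P(1/q)\prod_{v\mid D}(1+q_v^{-1})^{-1},
$$
which proves the second assertion.

We have $\log P(1/q)=\sum_{j\ge1}s_j/(jq^j)$ with $|s_j|\le\min(3(q^j+1),2nq^{j/2})$. Splitting the sum at $j=2\log_2n$ gives $|\log P(1/q)|\le3\log\log n+O(1)$. The same splitting, by $\deg v$, gives $\sum_{v\mid D}q_v^{-1}\le\log\log n+O(1)$.
\end{proof}

\begin{lemma}\label{tv}
The total variation distance between $\mu$ and $\frac12(\mu_{2n}+\mu_{2n+1})$ is $O_n(1/q)$.
\end{lemma}

\begin{proof}
Modulo scalars, the bundle $\cO\oplus\cO(t)$ has $q^3-q$ automorphisms if $t=0$ and $(q-1)q^{t+1}$ if $t\ge1$. Hence the points with $t\le1$ have total mass $1-O(1/q)$, and
$$
\mu(\cE)=\frac{q^{3-n}}{2\,|\mathrm{Aut}\,\cE|}\,(1+O_n(1/q)).
$$
Take a point with $t\le 1$, choose $d\in\{2n,2n+1\}$ with $d\equiv t \pmod 2$, and twist $\cE$ to have degree $d+2$. Then $\mu_d(\cE)=\nu/(q^{d+1}|\mathrm{Aut}\,\cE|)$, where $\nu$ counts the nowhere vanishing sections of $\cE$ that pass through the marked lines.

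The local sections through the marked lines form a bundle containing $\cE(-D)$. It is globally generated and has $h^0=d+4-n$. The sections that vanish somewhere in $\cE$ are cut out by a resultant of degree $d+2$, which is not identically zero by global generation. So $\nu=q^{d+4-n}(1+O_n(1/q))$, and $\mu_d(\cE)=2\mu(\cE)(1+O_n(1/q))$.
\end{proof}

From now on $d\ge n$. The $L$-function of $f$ has degree $n-4$, so $\sum_{\deg E=d}a(E)=0$. Summing (\ref{whit}) along lines through the origin, we get $f([d,0])=0$ and, for $z\ne0$,
\begin{equation}\label{hyp}
f([d,z])=q^{-(d-1)/2}\sum_{m\in H_z(\Fq)}a(m),
\end{equation}
where $H_z$ is the hyperplane $z=0$ in $\PP^d=\PP(V_d)$. By Lemma \ref{norm}, Theorem \ref{sup} follows from the next statement.

\begin{theorem}[Universal supremum bound -- reformulation]\label{sup2}
At every point of $Y_D$ we have $|f|\le2^{n-3}(1+2\sqrt q)$.
\end{theorem}

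The factor $\sqrt q$ is needed, since $f([0,0])=(q-1)/\sqrt q$.

\subsection{Denominators}

The geometry of $H_z$ is governed by the rational approximations to $z$. We describe them over $\overline{\mathbb F}_q$. What follows is an elementary version of Sawin's description of virtual cusps and their heights \cite{Sa}.

For a divisor $G$ of degree at most $d+1$, let $\langle G\rangle\subset V_d^*$ be the annihilator of the forms divisible by $G$. The space $V_d$ surjects onto the functions on any divisor of degree at most $d+1$. Hence
\begin{equation}\label{gcd}
\langle G\rangle\cap\langle G'\rangle=\langle\gcd(G,G')\rangle
\quad\text{if }\deg\mathrm{lcm}(G,G')\le d+1 .
\end{equation}

\begin{definition}
A \emph{denominator} of $z\neq0$ is a divisor $G$ that is minimal, for divisibility, subject to $z\in\langle G\rangle$. Let $S_G$ be the set of geometric points of $D$ that divide $G$, and put
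$$
\tau_G=d+2-2\deg G+|S_G| .
$$
We call $G$ \emph{critical} if $\tau_G\ge2$.
\end{definition}

By (\ref{gcd}), a divisor of degree at most $d+1$ is divisible by at most one denominator.

For a set $S$ of geometric points of $D$, let $D_S$ be their product, let $e_S=d-|S|$, and define $z_S\in V_{e_S}^*$ by $z_S(M)=z(D_SM)$. Let $b_S$ be the least degree of a divisor $B$ with $z\in\langle BD_S\rangle$, and put
$$
t_S=e_S+2-2b_S .
$$
Sylvester's theorem on Hankel forms \cite[\S1.3]{IK}, valid in every characteristic, says that $t_S\ge0$ and that, for $e_1+e_2=e_S$, the bilinear form $z_S(M_1M_2)$ on $V_{e_1}\times V_{e_2}$ has rank
\begin{equation}\label{rank}
\min(e_1+1,\,e_2+1,\,b_S).
\end{equation}

\begin{lemma}\label{balls}
If $G$ is a denominator and $|S\sd S_G|\le\tau_G$, then $t_S=\tau_G-|S\sd S_G|$. The Hamming balls $\{S:|S\sd S_G|<\tau_G\}$ are pairwise disjoint, and their union is $\{S:t_S\ge1\}$.
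\end{lemma}

\begin{proof}
Put $B=G/\gcd(G,D_S)$. Then $e_S+2-2\deg B=\tau_G-|S\sd S_G|$. Suppose that $z\in\langle B'D_S\rangle$ and $\deg B+\deg B'\le e_S+1$. Then (\ref{gcd}) applies to $G$ and $B'D_S$, so $G\mid B'D_S$, that is, $B\mid B'$.

If $2\deg B\le e_S+2$, this rules out $\deg B'<\deg B$. So $b_S=\deg B$, which is the first assertion.

Now let $t_S\ge1$, and take $B'$ of degree $b_S$ with $z\in\langle B'D_S\rangle$. Some denominator $G$ divides $B'D_S$. For it $B\mid B'$, so its ball contains $S$. Conversely, if the ball of a denominator $G$ contains $S$, then $\deg B+\deg B'=2b_S\le e_S+1$, so $G\mid B'D_S$. This determines $G$.
\end{proof}

In particular there are finitely many critical denominators. For each of them let
$$
Z_G=\{m\in\PP^d:\ G^2/D_{S_G}\text{ divides }m\},
$$
a linear subspace of $H_z$ of dimension $\tau_G-2$. Every $m\in Z_G$ is divisible by $G$, so these subspaces are pairwise disjoint. We denote their union by $Z$.

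\section{Geometrization}

We now replace the function $a$ by a sheaf, and the sum (\ref{hyp}) by cohomology. In this section all varieties are over $\overline{\mathbb F}_q$. We use the formalism of perverse sheaves \cite{BBD} and three standard facts.

\begin{enumerate}
\item[(A)] \textbf{Artin's theorem} \cite{BBD}. For an affine morphism $p$, the functor $p_*$ is right $t$-exact and $p_!$ is left $t$-exact.

\item[(B)] \textbf{The Gysin map.} Let $i$ be the inclusion of the zero locus of a section of a line bundle, with local equation $\varphi$. The Gysin map $i^*\cA(-1)[-2]\to i^!\cA$ is an isomorphism at each point where the vanishing cycles $\Phi_\varphi(\cA)$ are zero. This holds because the direct image from the complement, restricted to $\varphi=0$, is the inertia cohomology of the nearby cycles. Vanishing cycles commute with finite direct images, and $\Phi_\varphi(\Ql)$ is zero where $\varphi$ is smooth \cite{SGA}.

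\item[(C)] \textbf{Deligne's theorem on Euler characteristics} \cite{Il}. On a proper variety, two complexes have the same Euler characteristic if their classes agree in the Grothendieck group of every strict henselization. The $\Ql$-version follows from the one with finite coefficients by reduction modulo $\ell$.
\end{enumerate}

\subsection{Symmetric powers}

Let $s:X^e\to X^{(e)}=\PP^e$ be the quotient map. For a sheaf $\cA$ on $X$ put $\cA^{(e)}=(s_*\cA^{\boxtimes e})^{\mathfrak S_e}$. The following properties are standard \cite{Dr,La}. The sheaf $\cL^{(e)}$ has weights $\le0$ and trace function $a$. The complex $\cL^{(e)}[e]$ is a simple perverse sheaf. Multiplication $\PP^h\times\PP^e\to\PP^{h+e}$ is \'etale on coprime pairs, and there it pulls $\cL^{(h+e)}$ back to $\cL^{(h)}\boxtimes\cL^{(e)}$. Finally, (\ref{H1}) and the K\"unneth formula give
\begin{equation}\label{kunneth}
R\Gamma_c(U^{(h)},\cL^{(h)}[h])=\textstyle\bigwedge^hH^1_c(U,\cL),
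\quad\text{placed in degree }0 .
\end{equation}
Put $\cK=\cL^{(d)}[d]$. Since $d>n-4$, we have $R\Gamma(\PP^d,\cK)=0$.

\subsection{Local model}

Locally, the Hecke eigenvalues look like the divisor function. This idea goes back to Deligne and Drinfeld \cite{Dr}. For $e_1+e_2+|S|=e$, consider the finite map
$$
\pi_{S,e_1,e_2}:\PP^{e_1}\times\PP^{e_2}\to\PP^e,\qquad (M_1,M_2)\mapsto D_SM_1M_2 .
$$

\begin{lemma}[Local model]\label{local}
On the strict henselization of $\PP^e$ at any point, $\cL^{(e)}$ is an iterated extension of the complexes $(\pi_{S,e_1,e_2})_*\Ql[-|S|]$, each occurring once.
\end{lemma}

\begin{proof}
Let $\cJ$ be the constant sheaf on $X\setminus D$, extended by zero. On every strict henselization of $X$ there is an exact sequence
$$
0\to\Ql\to\cL\to\cJ\to0 .
$$
This is clear outside $D$, and at $D$ it expresses that the monodromy is unipotent and non-trivial.

The inverse image under $s$ of a strict henselization of $\PP^e$ is a disjoint union of strict henselizations of $X^e$. There these sequences give an $\mathfrak S_e$-stable filtration of $\cL^{\boxtimes e}$. Hence $\cL^{(e)}$ locally has a filtration with associated graded sheaf
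$$
(\Ql\oplus\cJ)^{(e)}=\bigoplus_{e_1+e'=e}(\pi_{\emptyset,e_1,e'})_*(\Ql\boxtimes\cJ^{(e')}).
$$
Now $\cJ^{(e')}$ is the constant sheaf on the complement of the hyperplanes $\{M: x\mid M\}$, $x\in D$, extended by zero. Its Mayer--Vietoris resolution has the constant sheaf on $\{M:D_S\mid M\}$ in degree $|S|$.
\end{proof}

The functors that we apply to this d\'evissage are \'etale local. They are computed modulo powers of $\ell$, where the filtration descends to an \'etale neighbourhood.

\subsection{Euler characteristic}

\begin{proposition}\label{euler}
For $z\ne0$ we have $(-1)^{d-1}\chi(H_z,\cL^{(d)})=2^{n-3}-\delta(z)$, where
$$
\delta(z)=\sum_{G\ \mathrm{critical}}\ \sum_{j=0}^{\tau_G-2}\binom{n-3}{j}\ \le\ 2^{n-2}.
$$
\end{proposition}

\begin{proof}
Apply (C) and Lemma \ref{local} on $H_z$ and on $\PP^d$, and subtract, recalling that $\chi(\PP^d,\cL^{(d)})=0$. The non-vanishing locus in $\PP^{e_1}\times\PP^{e_2}$ of a bilinear form has Euler characteristic equal to the rank of the form. The sum of the ranks (\ref{rank}) over $e_1+e_2=e_S$ is
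$$
b_S(e_S+2-b_S)=\tfrac14\big((e_S+2)^2-t_S^2\big).
$$
Since $n\ge3$, we have $\sum_S(-1)^{|S|}(e_S+2)^2=0$. Therefore $\chi(H_z,\cL^{(d)})=\frac14\sum_S(-1)^{|S|}t_S^2$. As $t_S\equiv d-|S|\pmod2$, exactly $2^{n-1}$ of the $t_S$ are odd, and
$$
(-1)^{d-1}\chi(H_z,\cL^{(d)})=2^{n-3}-\sum_S(-1)^{t_S}\lfloor t_S^2/4\rfloor .
$$
Split the last sum into the balls of Lemma \ref{balls}. Since
$$
\sum_{t\ge0}(-1)^t\lfloor t^2/4\rfloor u^t=\frac{u^2}{(1+u)^3(1-u)},
$$
the ball of $G$ contributes $c_{\tau_G-2}$, where $\sum_j c_ju^j=(1+u)^{n-3}/(1-u)$. This is the formula for $\delta(z)$.

The size of that ball is the coefficient of $u^{\tau_G-1}$ in $(1+u)^n/(1-u)$. It is at least $c_{\tau_G-1}+3c_{\tau_G-2}\ge4c_{\tau_G-2}$. The balls are disjoint, so $4\delta(z)\le2^n$.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}[Concentration in two degrees]\label{vanishing}
For every $z\ne0$ we have $H^r(H_z,\cL^{(d)})=0$ unless $r\in\{d-1,d\}$. If $z$ has no critical denominator, only $r=d-1$ occurs.
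\end{theorem}

Write $H=H_z$, and let $i:H\to\PP^d$ be the inclusion. We first compare $i^!\cK$ with $i^*\cK$ away from $Z$, and then describe $i^!\cK$ along $Z$.

\begin{lemma}\label{off}
The Gysin map $i^*\cK(-1)[-2]\to i^!\cK$ is an isomorphism on $H\setminus Z$.
\end{lemma}

\begin{proof}
Let $m\in H$. By (B) and Lemma \ref{local}, the map is an isomorphism at $m$ provided that, for each factorization $m=D_SM_1M_2$, the bilinear form $z_S$ has non-zero differential at $(M_1,M_2)$. The differential vanishes exactly when
$$
z\in\langle D_SM_1\rangle\cap\langle D_SM_2\rangle .
$$
Since $z\in\langle m\rangle$, exactly one denominator $G$ divides $m$. The condition is therefore equivalent to
\begin{equation}\label{crit}
G\mid D_SM_1\quad\text{and}\quad G\mid D_SM_2 .
\end{equation}
In that case $G^2\mid D_Sm$, so $G$ is critical and $m\in Z_G$.
\end{proof}

Fix a critical denominator $G$, and let $U$ be the complement of its support in $X$. The space $Z_G$ is a finite disjoint union of locally closed strata
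$$
\Sigma_E=\{AE:\ A\in U^{(h)}\}\simeq U^{(h)} .
$$
Here $E$ is a multiple of $G^2/D_{S_G}$ with the same support as $G$, and $h=d-\deg E$.

\begin{lemma}[Main lemma]\label{main}
Every simple constituent of every perverse cohomology sheaf of $(i^!\cK)|_{\Sigma_E}$ is isomorphic to $\cL^{(h)}[h]$.
\end{lemma}

\begin{proof}
The complexes on $U^{(h)}$ with this property are closed under shifts and extensions. Put $e=\deg E$. Multiplication $U^{(h)}\times\PP^e\to\PP^d$ is \'etale along $U^{(h)}\times\{E\}$. So we may compute on $U^{(h)}\times\PP^e$ with the sheaf $\cL^{(h)}\boxtimes\cL^{(e)}$.

Apply Lemma \ref{local} to the second factor at $E$, leaving the first factor global. The functor $i^!$ commutes with finite direct images. It is therefore enough to treat, for each factorization $E=D_SE_1E_2$, the complex
$$
\mathcal C=\iota^!(\cL^{(h)}\boxtimes\Ql)\big|_{U^{(h)}\times\{(E_1,E_2)\}},
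$$
where $\iota$ is the inclusion of the locus $z_S(AM_1M_2)=0$ in $U^{(h)}\times\PP^{e_1}\times\PP^{e_2}$, and $e_j=\deg E_j$.

\medskip\noindent\textbf{Case 1: $G$ fails to divide one of $D_SE_1$, $D_SE_2$.}
Fix $A\in U^{(h)}$, and apply Lemma \ref{local} to $\cL^{(h)}$ at $A$. This introduces the factorizations $A=D_{S'}A_1A_2$, with $S'$ disjoint from $S$. Since $A$ and $E$ are coprime, multiplication is \'etale at $(A_1,E_1)$ and at $(A_2,E_2)$. So the equation is locally the bilinear form $z_{S\cup S'}$ at the point $(A_1E_1,A_2E_2)$. As $A$ is prime to $G$, condition (\ref{crit}) fails there.

Thus $\cL^{(h)}\boxtimes\Ql$ has no vanishing cycles at any point of $U^{(h)}\times\{(E_1,E_2)\}$. By (B), $\mathcal C\simeq\cL^{(h)}(-1)[-2]$.

\medskip\noindent\textbf{Case 2: $G$ divides both.}
The set $S$ lies in the support of $G$, so $B=G/D_S$ is a divisor, and $B\mid E_1$. Choose an affine coordinate $T$ with $\infty\in U$, and regard forms as polynomials in $T$. Since $z\in\langle G\rangle$, the form $z_S$ factors through a linear form $\beta$ on $\overline{\mathbb F}_q[T]/(B)$.

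Represent $A\in U^{(h)}$ by the polynomial that takes the value $1$ at a fixed point of $G$. It is a unit modulo $B$. Near $(E_1,E_2)$ take $M_1$ and $M_2$ to be monic, and write $M_1=BQ+\rho$ with $\deg\rho<\deg B$. In the coordinates $(A,Q,\rho,M_2)$ the equation is
$$
\beta(A\rho M_2)=0,
$$
and the section $U^{(h)}\times\{(E_1,E_2)\}$ lies in $\rho=0$.

The substitution $\rho\mapsto A\rho\bmod B$ is an automorphism over $U^{(h)}$. It fixes the section and preserves the sheaf, which is pulled back from $U^{(h)}$. It turns the equation into $\beta(\rho M_2)=0$, in which $A$ does not appear. By the K\"unneth formula for $\iota^!$, the complex $\mathcal C$ is the tensor product of $\cL^{(h)}$ with a constant complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
The complement of $H$ is affine and $R\Gamma(\PP^d,\cK)=0$. So (A) and the two localization sequences give
\begin{equation}\label{artin}
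H^r(H,i^*\cK)=0\ \ (r\le-2),\qquad H^r(H,i^!\cK)=0\ \ (r\ge2).
\end{equation}

By (A) again, $i^!\cK$ has perverse degrees at most $1$. Restriction is right $t$-exact, so the same holds for $(i^!\cK)|_{\Sigma_E}$. Lemma \ref{main} and (\ref{kunneth}) now show that $H^r_c(\Sigma_E,i^!\cK)=0$ for $r\ge2$. Also, $\cK|_{\Sigma_E}$ is a direct sum of copies of $\cL^{(h)}[d]$, so its compactly supported cohomology lies in degree $h-d<0$. Assembling the strata, we obtain
\begin{equation}\label{onZ}
H^r(Z,i^*\cK)=0\ \ (r\ge0),\qquad H^r(Z,(i^!\cK)|_Z)=0\ \ (r\ge2).
\end{equation}

Let $r\ge1$. By Lemma \ref{off}, the group $H^r_c(H\setminus Z,i^*\cK)$ is isomorphic to the middle term of the exact sequence
$$
H^{r+1}(Z,(i^!\cK)|_Z)\to H^{r+2}_c(H\setminus Z,i^!\cK)\to H^{r+2}(H,i^!\cK).
$$
The outer terms vanish by (\ref{onZ}) and (\ref{artin}). Together with the first part of (\ref{onZ}), this gives $H^r(H,i^*\cK)=0$. If $Z$ is empty, the argument also applies to $r=0$. Since $\cK=\cL^{(d)}[d]$, the theorem follows.
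\end{proof}

\section{Hecke Eigensheaf}

\subsection{Construction}

Let $\check\PP^d$ be the dual projective space, and let $p_1,p_2$ be the projections from the incidence variety $\{(m,z):z(m)=0\}$. Following \cite{Dr,La}, define the Radon transform
$$
\cS_f=p_{2*}p_1^*\cK[d-1].
$$
Its stalk at $z$ in degree $-d+j$ is $H^{d-1+j}(H_z,\cL^{(d)})$. By (\ref{hyp}), its trace function is a constant multiple of $f$. It is the Hecke eigensheaf in the realization of degree $d$.

Let $\Omega\subset\check\PP^d$ be the set of $z$ with no critical denominator. For each $S$ with $e_S$ even, put $W_S=\{z:t_S\ge2\}$. This is the union of the spaces $\PP\langle BD_S\rangle$ over $B\in\PP^{e_S/2}$, so it is irreducible of dimension at most $d-1$. By (\ref{rank}), it is the hypersurface defined by a Hankel determinant of size $e_S/2+1$.

By Lemma \ref{balls}, a critical denominator with $\tau_G=2$ places $z$ on $W_{S_G}$, and one with $\tau_G\ge3$ places $z$ on at least two of the $W_S$. Since the balls are disjoint, we get
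\begin{equation}\label{walls}
\check\PP^d\setminus\Omega=\bigcup_S W_S,\qquad
\delta(z)=1\ \text{ if $z$ lies on exactly one }W_S .
\end{equation}

\begin{proposition}\label{sheaf}
The complex $\cS_f$ is a geometrically simple perverse sheaf. Its restriction to $\Omega$ is $\cR[d]$, with $\cR$ lisse of rank $2^{n-3}$. For every $z\neq0$,
$$
\dim H^{d-1}(H_z,\cL^{(d)})\le2^{n-3},\qquad \dim H^{d}(H_z,\cL^{(d)})\le2^{n-2}.
$$
\end{proposition}

\begin{proof}
On complexes with $R\Gamma=0$, the Radon transform is an equivalence, by the inversion formula \cite{Br}. On such complexes it agrees with the $!$-transform along the complement of the incidence variety, so it is left $t$-exact by (A). It commutes with duality, and is therefore $t$-exact. Hence $\cS_f$ is simple and perverse.

By Theorem \ref{vanishing} and Proposition \ref{euler}, its stalks on $\Omega$ lie in degree $-d$ and have dimension $2^{n-3}$. Thus $\cS_f$ is the middle extension of a local system of that rank on a dense open set, and its cohomology sheaf in degree $-d$ is the ordinary direct image of this local system. Such a direct image has stalks of dimension at most $2^{n-3}$, and is lisse where equality holds. Finally, Theorem \ref{vanishing} and Proposition \ref{euler} give
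$$
\dim H^d=\dim H^{d-1}-2^{n-3}+\delta(z)\le\delta(z)\le2^{n-2}. \qedhere
$$
\end{proof}

\subsection{Monodromy}

\begin{proposition}\label{mono}
Let $d\ge2n$. The geometric and arithmetic monodromy groups of $\cR(\frac{d-1}2)$ both equal $\mathrm{Sp}(2^{n-3})$.
\end{proposition}

\begin{proof}
\textbf{The pairing.} The alternating form on $\cL$ induces a $(-1)^d$-symmetric form on $\cL^{(d)}$, which makes $\cK$ self-dual up to a Tate twist. Cup product on the hyperplanes gives a pairing $\cR\otimes\cR\to\Ql(1-d)$, defined over $\Fq$. It is perfect by Lemma \ref{off}, and its sign is $(-1)^d(-1)^{d-1}=-1$. So both groups lie in $\mathrm{Sp}(2^{n-3})$.

\textbf{The hypersurfaces $W_S$ are distinct.} Let $S\ne S'$, with $e_S$ and $e_{S'}$ even. Choose a reduced divisor $B$, prime to $D$, of degree $(e_S+2-|S\sd S'|)/2$. This is a positive integer because $d\ge2n$. A general $z\in\langle BD_S\rangle$ has the denominator $G=BD_S$, with $\tau_G=|S\sd S'|\ge2$. Lemma \ref{balls} gives $t_S\ge2$ and $t_{S'}=0$. Hence $W_S\not\subset W_{S'}$.

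\textbf{Transvections.} By (\ref{walls}), we now have $\delta=1$ at a general point of $W_S$. At the generic point of a divisor, the stalk of a middle extension consists of the inertia invariants, in a single degree. By Proposition \ref{euler}, these invariants have codimension one. So the inertia group of $W_S$ acts by symplectic transvections.

Projective space is simply connected. By purity of the branch locus, the conjugates of these inertia groups topologically generate the geometric fundamental group of $\Omega$. The geometric monodromy group is thus generated, as an algebraic group, by transvections, and it is irreducible by Proposition \ref{sheaf}. By the lemma of Kazhdan and Margulis \cite[5.10--5.11]{De1}, an irreducible subgroup of a symplectic group generated in this way is the whole group.
\end{proof}

The rank $2^{n-3}$ and the special role of the divisors $W_S$, known as wobbly divisors, are familiar from the geometric Langlands correspondence over $\mathbb C$; see \cite{DP} for $n=5$.

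\section{Proof of the Supremum and Value Distribution Theorems}

\begin{proof}[Proof of Theorems \ref{sup2} and \ref{sup}]
Given a point of $Y_D$, choose a realization $[d,z]$ with $d\ge n$. If $z=0$, then $f$ vanishes there. Otherwise (\ref{hyp}), the trace formula and Theorem \ref{vanishing} give
$$
f([d,z])=(-1)^{d-1}q^{-(d-1)/2}\Big(\mathrm{Tr}(\Fr\,|\,H^{d-1})-\mathrm{Tr}(\Fr\,|\,H^{d})\Big),
$$
where $H^r=H^r(H_z,\cL^{(d)})$. By Deligne's theorem \cite{De2}, the eigenvalues of Frobenius on $H^r$ have modulus at most $q^{r/2}$. Proposition \ref{sheaf} now gives
$$
|f([d,z])|\le2^{n-3}+2^{n-2}\sqrt q .
$$
This is Theorem \ref{sup2}, and Lemma \ref{norm} turns it into Theorem \ref{sup}. For $z\in\Omega$ the second term is absent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
By Lemmas \ref{norm} and \ref{tv}, it is enough to find the limiting distribution of $f([d,z])$, normalized by (\ref{whit}), for $d\in\{2n,2n+1\}$ and $z$ uniform. By (\ref{walls}) we may restrict to $z\in\Omega(\Fq)$, at a cost of $O_n(1/q)$. There
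$$
f([d,z])=(-1)^{d-1}\,\mathrm{Tr}\big(\Fr_z\,|\,\cR(\tfrac{d-1}2)\big).
$$
Signs are immaterial, because $-1$ lies in the symplectic group.

Fix $j\ge1$. The sum of the compactly supported Betti numbers of $\cR^{\otimes j}$ on $\Omega$ is $O_{n,j}(1)$, uniformly in $q$ and $f$. This follows from \cite{SFFK}, which attaches to each complex a complexity that bounds its Betti numbers. The complexity is controlled under the six operations and passage to direct summands, independently of the characteristic. For a sheaf on $\PP^1$ it is bounded in terms of the rank, the number of singular points and the Swan conductors, so it is $O_n(1)$ for $\cL$.

The trace formula, Deligne's theorem and Proposition \ref{mono} therefore give
$$
\frac1{|\Omega(\Fq)|}\sum_{z\in\Omega(\Fq)}f([d,z])^j
=\int_{\mathrm{USp}(2^{n-3})}(\mathrm{Tr}\,g)^j\,dg+O_{n,j}(q^{-1/2}).
$$
The limit law has compact support, so convergence of moments implies weak convergence. As $n\to\infty$, the trace on $\mathrm{USp}(2^{n-3})$ converges in law to the standard Gaussian \cite{DS}.
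\end{proof}

\end{document}
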